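\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ind}{\mathbf 1}
\title{Percolation of nodal sets for isotropic Gaussian fields\\ in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a smooth centered isotropic Gaussian field on $\RR^d$, $d\geq3$, whose covariance is $O((\log r)^{-4})$ at distance $r$. The covariance may change sign. We prove that for every $b>0$ there is $c>0$ such that, almost surely and for all $|\ell|\leq c$, each of the sets
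\[
 \{F>\ell\},\qquad\{F<\ell\},\qquad\{F=\ell\}
\]
has an unbounded component inside the slab $\RR^2\times[-b,b]\times\{0\}^{d-3}$. In particular, the nodal set of the monochromatic random wave percolates in every dimension $d\geq3$, as conjectured by Sarnak. Earlier results required positive and rapidly decaying correlations, or a large dimension. We extract independent signs from the field and bend a plane according to these signs. On the resulting surface, $F$ exceeds a sign-symmetric planar field by a positive constant. We then show, without positive association, that this planar field percolates at every negative level.
\end{abstract}

\tableofcontents

\section{Introduction and results}\label{sec:introduction}

The two-sided level set $\{|F|\leq a\}$ of a random function becomes thinner as $a$ decreases. One may ask how thin it can be while still carrying long paths. For the planar discrete Gaussian free field, Fang and Xu~\cite{FX} proved that a width independent of the size of the box is enough. On a lattice this width cannot be zero. For a smooth field, however, the band of width zero is the nodal set, which is typically a union of hypersurfaces. Can one of them extend to infinity?

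We show that this happens in every dimension $d\geq3$, for every smooth isotropic Gaussian field whose correlations have a mild logarithmic decay. The main example is the monochromatic random wave, the Gaussian solution of $\Delta F+F=0$. Theorem~\ref{thm:main} gives the unbounded component inside an arbitrarily thin neighborhood of a plane.

\subsection{The model and the crossing height}

Let $d\geq3$, and let $F$ be a centered Gaussian field on $\RR^d$ with covariance $\EE F(p)F(q)=K(|p-q|)$. We assume that
\begin{equation}\label{eq:assumption}
 K(0)=1,\qquad p\mapsto K(|p|)\text{ is }C^4,\qquad
 |K(r)|\leq Cg(r),\quad g(r)=\frac1{\log^4(2+r)}.
\end{equation}
We work with the $C^1$ version of $F$. The monochromatic random wave is the field whose spectral measure is uniform on the unit sphere. Its covariance is a multiple of $r^{1-d/2}J_{d/2-1}(r)$, and equals $\sin r/r$ when $d=3$. It satisfies~\eqref{eq:assumption}. So do the band-limited isotropic ensembles and the Bargmann--Fock field.

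For $b>0$, let
\[
 \mathbb S_b=\RR^2\times[-b,b]\times\{0\}^{d-3}.
\]
The critical level $\ell_c$ is the supremum of those $\ell$ for which $\{F>\ell\}$ has an unbounded component with positive probability. The crossing height $H_N$ is the infimum of those $a\geq0$ for which a connected subset of $\{|F|\leq a\}$ meets both $[-N,N]^d$ and the complement of $(-2N,2N)^d$.

\subsection{Percolation in every slab and its consequences}

\begin{theorem}[Unbounded level sets in every slab]\label{thm:main}
Assume~\eqref{eq:assumption}. For every $b>0$ there is $c>0$ such that, almost surely, for all $\ell\in[-c,c]$, each of the three sets
\[
 \{F>\ell\}\cap\mathbb S_b,\qquad\{F<\ell\}\cap\mathbb S_b,\qquad\{F=\ell\}\cap\mathbb S_b
\]
has an unbounded connected component.
\end{theorem}

The proof is completed in Section~\ref{sec:completion}. It gives no useful numerical value for $c$.

\begin{corollary}[Nodal percolation and vanishing crossing height]\label{cor:main}
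Under~\eqref{eq:assumption}, one has $\ell_c>0$. Almost surely, $\{F=0\}$ has an unbounded component, and $H_N=0$ for all large $N$. In particular, these conclusions hold for the monochromatic random wave in every dimension $d\geq3$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\ell=c$ and with $\ell=0$. An unbounded nodal component meets $[-N,N]^d$ for all large $N$, and it leaves every box.
\end{proof}

We do not prove that the unbounded component is unique, and we say nothing about the behavior at $\ell_c$.

\subsection{Earlier work}

\paragraph{Nodal percolation in dimension at least three.}
On the basis of simulations by Barnett, Sarnak conjectured that the nodal set of the monochromatic wave has a giant component when $d\geq3$; see the introduction of~\cite{DRRV}. The closest result is that of Duminil-Copin, Rivera, Rodriguez and Vanneuville~\cite{DRRV}. They prove that $\ell_c>0$ for the Bargmann--Fock field, and more generally for a class of positively correlated fields with rapid decay, by constructing an unbounded component in a thick slab. They also deduce an unbounded nodal hypersurface from the percolation of both signs, and we use the same topological step. Rivera~\cite{Rivera} transferred their result to monochromatic waves in sufficiently high dimension, where the wave is locally close to the Bargmann--Fock field.

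In dimension three the covariance $\sin r/r$ is neither positive nor integrable, so these arguments do not apply. We know of no earlier proof of the conjecture in that dimension. Lattice analogues of the inequality $\ell_c>0$ are due to Campanino and Russo~\cite{CR} for Bernoulli site percolation, and to Drewitz, Pr\'evost and Rodriguez~\cite{DPR} for the free field.

\paragraph{Planar crossings without positive association.}
In the plane, Alexander~\cite{Alexander} proved that level lines are bounded for positively correlated fields, and Beffara and Gayet~\cite{BG} obtained crossing estimates. Muirhead, Rivera and Vanneuville, with an appendix by K\"ohler-Schindler~\cite{MRV}, proved that $\ell_c=0$ for planar Gaussian fields without assuming positive correlations. They show that crossing levels concentrate when the saddle point that determines them is delocalized, and then run a crossing argument with sprinkling.

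Sections~\ref{sec:levels} and~\ref{sec:planar} follow this strategy. We cannot quote their theorem, because our planar field is not Gaussian and lives on a random surface. The concentration argument goes back to Talagrand~\cite{Talagrand} and Chatterjee~\cite{Chatterjee}. The geometric argument in Lemma~\ref{lem:rsw} is Tassion's~\cite{Tassion}, and Lemma~\ref{lem:decoupling} adapts an inequality of Muirhead~\cite{Muirhead}.

\paragraph{Two-sided crossings for the free field.}
The question of a bounded crossing height for the planar discrete free field was raised in~\cite{AGS}, studied in~\cite{GNQ}, and answered in~\cite{FX}. Two devices from~\cite{FX} suggested our approach. One is to reserve independent pieces of the randomness of the field for local improvements. The other is to combine planar duality and sign symmetry with a deterministic shift. No theorem from that paper is used below.

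\paragraph{The role of the present arguments.}
A third dimension should act as an enhancement of a critical planar model. The usual enhancement argument of Aizenman and Grimmett~\cite{AG} changes the configuration near a pivotal point and nowhere else. A monochromatic wave is analytic, so no such change is possible. The main new step is Theorem~\ref{thm:comparison}, which replaces the local modification by a pointwise inequality on a random surface. The second is Theorem~\ref{thm:sharp}, which proves concentration jointly in the field and the surface.

\section{Proof overview and reductions}\label{sec:overview}

\subsection{Reduction to dimension three}

The restriction of $F$ to $\RR^3\times\{0\}^{d-3}$ satisfies~\eqref{eq:assumption}, so we assume $d=3$ from now on. The spectral measure $\mu$ of $F$ is rotation invariant. It is therefore a mixture, with some law $\rho(d\kappa)$, of the uniform probability measures on the spheres of radius $\kappa$. Since $K$ tends to zero, $\rho$ has no atom at zero. After a dilation of space, we may assume that $1$ belongs to the support of $\rho$. We may also assume $b\leq1$.

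\subsection{The surface comparison and the planar estimate}

We construct $L\geq2$ and $c_0>0$, together with a copy of $F$ and continuous random functions $h:\RR^2\to[-b,b]$ and $\phi:\RR^2\to\RR$, such that
\begin{align}
 &F(Lx,h(x))\geq\phi(x)+c_0\quad\text{for all }x\in\RR^2,\tag{S1}\label{eq:S1}\\
 &\PP\bigl(\{\phi\geq-t\}\text{ has an unbounded component}\bigr)>0\quad\text{for all }t>0.\tag{S2}\label{eq:S2}
\end{align}
Statement~\eqref{eq:S1} is Theorem~\ref{thm:comparison}, and~\eqref{eq:S2} is Theorem~\ref{thm:planar}.

For~\eqref{eq:S1}, we write $F$ as an independent remainder plus a sum of wave packets with independent Gaussian coefficients. Up to a uniformly small error, each coefficient is a symmetric variable plus a small multiple of an independent fair sign. A packet that is odd across the surface contributes positively if the surface is pushed up or down according to its sign. Three rounds of such pushes reach every point of the plane. Whatever has not been used to choose the surface remains symmetric, and it defines $\phi$.

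For~\eqref{eq:S2}, symmetry gives square crossings with probability at least $1/2$. If $\phi$ did not percolate, no small region could determine a crossing level with substantial probability. Hypercontractivity would then force crossing levels to concentrate, and concentration leads to percolation.

The concentration proof needs the displacement of the surface to take all values in an interval, including values near zero. Odd packets give almost no gain at such values. We therefore also use even packets: the displacement is small where the even packet has a positive sign, and large where it has a negative sign.

\paragraph{Organization.}
Section~\ref{sec:surface} constructs the surface for idealized packets. Section~\ref{sec:comparison} finds the packets inside $F$ and proves~\eqref{eq:S1}. Sections~\ref{sec:levels} and~\ref{sec:planar} prove~\eqref{eq:S2}, and Section~\ref{sec:completion} deduces the main theorem. Constants $C$ may change from line to line. They may depend on $K$, on $b$, and on parameters already fixed, but never on a position in the plane, a rectangle, or a mesh.

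\section{A random surface and independent signs}\label{sec:surface}

\subsection{Tiles and profiles}

Let $\Gamma$ be the group of isometries of $\RR^2$ preserving $\ZZ^2$. The \emph{sites} are the points of $J=\frac12\ZZ^2$. A site $j$ has type $r(j)=1$, $2$ or $3$ according as it is a vertex, an edge midpoint or a face center of $\ZZ^2$. Consider the tiles
\[
 [-0.3,0.3]^2,\qquad[0.3,0.7]\times[-0.1,0.1],\qquad[0.1,0.9]^2
\]
and their images under $\Gamma$. There is one tile centered at each site. The tiles cover the plane, and two tiles of the same type are at distance at least $0.2$. Mollifying small neighborhoods of the tiles with a radial kernel gives functions $\chi_j\in C_c^\infty(\RR^2)$, permuted by $\Gamma$, such that
\begin{equation}\label{eq:chi}
 0\leq\chi_j\leq1,\qquad\sum_j\chi_j^2\geq1,\qquad
 \supp\chi_j\cap\supp\chi_k=\varnothing\ \text{ if }j\neq k,\ r(j)=r(k).
\end{equation}
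Let $P(j)$ be the finite set of sites $k$ of smaller type than $j$ such that $\supp\chi_k$ meets $\supp\chi_j$.

Fix $0<\delta\leq b/3$ and an integer $n\geq2$ with $2^{-n}\leq\delta^3$. Divide $[-1,1]$ into $2^n$ equal intervals, and let $Y$ be the set of their midpoints. For $\theta\in[-1,1]^J$ and $y\in Y^{P(j)}$, put
\[
 h_\theta=\sum_{k\in J}\delta^{r(k)}\theta_k\chi_k,\qquad
 h_{j,y}=\sum_{k\in P(j)}\delta^{r(k)}y_k\chi_k.
\]
By~\eqref{eq:chi}, $|h_\theta|\leq3\delta\leq b$. To each site we attach one even profile and finitely many odd profiles:
\begin{align*}
 \Xi^0_{j,*}(x,z)&=\tfrac14\chi_j(x)^2\cos z,\\
 \Xi^0_{j,y}(x,z)&=\delta^{-r(j)}\chi_j(x)\sin\bigl(z-h_{j,y}(x)\bigr),\qquad y\in Y^{P(j)}.
\end{align*}
Let $I$ be the set of all the indices $(j,*)$ and $(j,y)$, and write $j(i)$ for the site of $i\in I$. The group $\Gamma$ permutes the profiles, with finitely many orbits. Each profile has the form
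\begin{equation}\label{eq:UV}
 \Xi_i^0(x,z)=U_i(x)\cos z+V_i(x)\sin z,
\end{equation}
where $U_i$ and $V_i$ are smooth and supported in $\supp\chi_{j(i)}$.

\subsection{The environment}

The \emph{environment} $\omega$ consists of the following independent variables. For each site $j$ there are $n$ fair signs, which encode a uniform element $y_j$ of $Y$, and a standard Gaussian $G_j$. For each $i\in I$ there is a fair sign $S_i$, which we regard as attached to $j(i)$. With $\Phi$ the normal distribution function, set
\[
 \theta_j=y_j+2^{-n}\bigl(2\Phi(G_j)-1\bigr),\qquad h=h_\theta,\qquad y(j)=(y_k)_{k\in P(j)}.
\]
The variables $\theta_j$ are independent and uniform on $[-1,1]$. Also, $|\theta_j|>1/2$ exactly when $|y_j|>1/2$, and $\theta_j$ has the sign of $y_j$.

We now define signs $\sigma_i$. Some indices are declared \emph{tied}, as follows.
\begin{itemize}
\item If $|y_j|<1/2$, then $(j,*)$ is tied and $\sigma_{j,*}=+1$.
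\item If $|y_j|>1/2$, then $(j,*)$ and $(j,y(j))$ are tied, with $\sigma_{j,*}=-1$ and $\sigma_{j,y(j)}=\sgn y_j$.
\end{itemize}
All other indices are \emph{free}, and for these $\sigma_i=S_i$. The set of tied indices and their signs depend only on $(y_j)$.

\begin{lemma}[The signs are independent]\label{lem:signs}
The variables $(\sigma_i)_{i\in I}$ are independent fair signs.
\end{lemma}
\begin{proof}
Condition on all variables attached to sites of type less than $r$. This determines the signs at those sites. It also fixes $y(j)$ for every site $j$ of type $r$. The signs at such a site are then functions of the variables attached to $j$, so different sites of type $r$ give independent families.

The sign $\sigma_{j,*}$ is fair. If it is $+1$, the other signs at $j$ are the variables $S_i$. If it is $-1$, one of these is replaced by $\sgn y_j$, which is conditionally fair and independent of them. Thus the signs of type $r$ are conditionally independent and fair. Apply this for $r=1,2,3$.
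\end{proof}

\begin{lemma}[A uniform gain on the surface]\label{lem:gain}
If $\delta$ is smaller than a universal constant, then for every environment and every $x\in\RR^2$,
\[
 \sum_{i\text{ tied}}\sigma_i\,\Xi_i^0(x,h(x))\geq\frac18.
\]
\end{lemma}
\begin{proof}
The implicit constants in this proof are universal. At most three sites satisfy $x\in\supp\chi_j$. Fix one of them, of type $r$. Since $|h|\leq3\delta$,
\[
 \Xi^0_{j,*}(x,h(x))=\tfrac14\chi_j(x)^2+O(\delta).
\]
Sites of smaller type contribute at most $2\delta\cdot2^{-n}\leq2\delta^4$ to $|h(x)-h_{j,y(j)}(x)|$. Sites of larger type contribute at most $2\delta^{r+1}$. Hence
\[
 h(x)-h_{j,y(j)}(x)=\delta^r\theta_j\chi_j(x)+O(\delta^{r+1}),
 \qquad
 \Xi^0_{j,y(j)}(x,h(x))=\theta_j\chi_j(x)^2+O(\delta).
\]
If $|y_j|<1/2$, the tied profile at $j$ contributes $\frac14\chi_j(x)^2+O(\delta)$. Otherwise the two tied profiles contribute $(|\theta_j|-\frac14)\chi_j(x)^2+O(\delta)$, and $|\theta_j|>1/2$. By~\eqref{eq:chi}, the total is at least $\frac14-O(\delta)$.
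\end{proof}

We fix such a $\delta$, and hence $n$ and $I$, for the rest of the paper.

\section{Wave packets and the surface comparison}\label{sec:comparison}

\subsection{Finding the profiles inside the field}

The profiles have compact support in $x$, so they need not belong to the Cameron--Martin space of $F$. They can be approximated by elements of that space once the horizontal variable is stretched. Put
\[
 w(x)=(1+|x|)^{-3},\qquad x\in\RR^2.
\]

\begin{lemma}[Independent wave packets]\label{lem:packets}
There are $L\geq2$, $\tau>0$, smooth functions $(\Xi_i)_{i\in I}$ on $\RR^2\times[-1,1]$, permuted by $\Gamma$ in the same way as the profiles, and a centered $C^1$ Gaussian field $F'$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If the $Z_i$ are independent standard Gaussians, independent of $F'$, then $F'+\sum_iZ_i\Xi_i$ has the law of $(x,z)\mapsto F(Lx,z)$ on $\RR^2\times[-1,1]$.
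\item For all $x$ and $|z|\leq1$,
\[
 \sum_i|\tau^{-1}\Xi_i-\Xi_i^0|(x,z)\leq\frac1{32},\qquad
 \bigl(|\Xi_i|+|\partial_z\Xi_i|\bigr)(x,z)\leq Cw(x-j(i)).
\]
\item The law of $F'$ is invariant under $\Gamma$, and $|\EE F'(x,z)F'(x',z')|\leq Cg(|x-x'|)$. The supremum of $|\partial_zF'|$ over $\supp\chi_j\times[-1,1]$ has moments of every order bounded uniformly in $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Definition and approximation.}
Let $\beta$ be a smooth real radial function on $\RR^2$, supported in $\{|k|\leq1/2\}$, with $\beta(0)=1$. Let $m_L>0$ be the $\rho$-mass of $[1-L^{-2},1+L^{-2}]$, and let $\rho_L$ be the normalized restriction of $\rho$ to this interval. With $U_i,V_i$ as in~\eqref{eq:UV} and $\nu=\sqrt{\kappa^2-|k/L|^2}$, define
\[
 \Xi_i^L(x,z)=\int\rho_L(d\kappa)\int_{\RR^2}\frac{dk}{(2\pi)^2}\,
 e^{\mathrm ik\cdot x}\beta(k/L)\bigl(\widehat U_i(k)\cos\nu z+\widehat V_i(k)\sin\nu z\bigr).
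\]
For $L\geq2$ we have $\nu\geq1/2$ on the domain of integration. The multipliers are real and radial, so these functions are real and are permuted by $\Gamma$.

Every $k$-derivative of $\beta(k/L)\cos\nu z$ is bounded uniformly in $L$, $\kappa$ and $|z|\leq1$. As $L\to\infty$, it converges locally uniformly in $k$ to the corresponding derivative of the constant $\cos z$, uniformly in $\kappa$ and $z$. The same holds with sines. Since $\widehat U_i$ and $\widehat V_i$ are Schwartz functions, integration by parts in $k$ gives
\[
 \sup_{x\in\RR^2,\,|z|\leq1}\frac{|\Xi_i^L-\Xi_i^0|(x,z)}{w(x-j(i))}\longrightarrow0.
\]
This is uniform in $i$, because there are finitely many orbits. The same integration by parts bounds $|\partial_z\Xi_i^L|$ by $Cw(x-j(i))$. The sum $\sum_iw(x-j(i))$ is bounded. We may therefore fix $L$ so that (b) holds for $\Xi_i=\tau\Xi_i^L$, whatever the value of $\tau$.

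\emph{Positivity of the remaining covariance.}
Let $\mathcal H$ be the real Hilbert space of functions $\psi\in L^2(\mu)$ with $\psi(-\zeta)=\overline{\psi(\zeta)}$. Let $e_p(\zeta)=e^{-\mathrm i\zeta\cdot p}$, so that $\langle e_p,e_q\rangle=K(|p-q|)$. In the coordinates $\zeta=(k/L,\pm\nu)$, the measure $\mu$ equals $\rho(d\kappa)\,dk/(4\pi\kappa\nu L^2)$ on each of the two half-spaces. Hence $\Xi_i^L(x,z)=\langle\psi_i,e_{(Lx,z)}\rangle$, where
\[
 \psi_i(k/L,\pm\nu)=\frac{\kappa\nu L^2}{2\pi m_L}\,\beta(k/L)\bigl(\widehat U_i(k)\mp\mathrm i\widehat V_i(k)\bigr)\ind_{\{|\kappa-1|\leq L^{-2}\}}.
\]
By Plancherel's theorem and the bounded overlap of the supports, every finitely supported real sequence $(t_i)$ satisfies
\[
 \Bigl\|\sum_it_i\psi_i\Bigr\|_{\mathcal H}^2
 \leq C\Bigl\|\sum_it_iU_i\Bigr\|_2^2+C\Bigl\|\sum_it_iV_i\Bigr\|_2^2
 \leq C_1\sum_it_i^2.
\]
Take $\tau=C_1^{-1/2}$. By duality, $\tau^2\sum_i\langle\psi_i,v\rangle^2\leq\|v\|^2$ for every $v\in\mathcal H$. Thus the operator $\mathrm{Id}-\tau^2\sum_i\psi_i\otimes\psi_i$ has a square root $Q$, which is a contraction.

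Let $F'(x,z)$ be the value at $Qe_{(Lx,z)}$ of an isonormal Gaussian process on $\mathcal H$. Its covariance is that of $F(Lx,z)$ minus $\sum_i\Xi_i\otimes\Xi_i$. This proves (a) and the invariance in (c). It also gives the covariance bound, because $\sum_iw(x-j(i))w(x'-j(i))\leq Cw(x-x')$.

Finally, $p\mapsto e_p$ is twice continuously differentiable in $\mathcal H$, with bounded derivatives, and $Q$ is a contraction. Kolmogorov's criterion gives a $C^1$ version of $F'$ with the stated moments.
\end{proof}

\subsection{A fair sign inside a Gaussian variable}

By Cram\'er's theorem, a Gaussian variable is not the sum of an independent variable and a nonzero multiple of a fair sign. The next lemma shows that such a decomposition holds up to a bounded error of smaller order than the sign.

For $0<\varepsilon<1$, let $W$ have density proportional to $e^{-V}$, where
\[
 V(t)=\frac{t^2}2+\log\cosh(\varepsilon t).
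\]
This law is symmetric, and $V''\geq1$. By Caffarelli's contraction theorem~\cite{Caffarelli}, the increasing map $\Theta$ that sends the standard Gaussian law to such a law is $1$-Lipschitz. Here $\Theta$ is also smooth and odd.

\begin{lemma}[Extraction of a sign]\label{lem:scalar}
Let $\sigma$ be a fair sign independent of $W$. There is a standard Gaussian variable $Z$, which is a function of $(W,\sigma)$, such that $|Z-W-\varepsilon\sigma|\leq\varepsilon^3$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the standard normal density. The two probability densities
\[
 \varphi(z)\,\frac{e^{\sigma\varepsilon z}}{\cosh(\varepsilon z)},\qquad\sigma=\pm1,
\]
have average $\varphi$. After translation by $-\varepsilon\sigma$, they become proportional to $e^{-V_\sigma}$, where
\[
 V_\sigma(t)=\frac{t^2}2+\log\cosh(\varepsilon t+\varepsilon^2\sigma).
\]
We have $|V_\sigma'-V'|\leq\varepsilon^3$ and $V''\geq1$. Therefore
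\[
 V'(t-\varepsilon^3)\leq V_\sigma'(t)\leq V'(t+\varepsilon^3).
\]
By monotonicity of the likelihood ratios, the law proportional to $e^{-V_\sigma}$ lies stochastically between those of $W-\varepsilon^3$ and $W+\varepsilon^3$. The increasing map $\Lambda_\sigma$ that sends the law of $W$ to this law thus satisfies $|\Lambda_\sigma(t)-t|\leq\varepsilon^3$. Set $Z=\varepsilon\sigma+\Lambda_\sigma(W)$.
\end{proof}

\subsection{The comparison}

Fix $\varepsilon$ so small that $\varepsilon^2\sum_i|\Xi_i|\leq\tau/32$ everywhere. Let $(N_i)_{i\in I}$ be independent standard Gaussians, and put $W_i=\Theta(N_i)$. Take $F'$, $(N_i)$ and the environment to be independent. For $\theta\in[-1,1]^J$ and $a\in[-1,1]^I$, define
\begin{equation}\label{eq:phi}
 \phi_{\theta,a}(x)=F'(x,h_\theta(x))+\sum_i(W_i+\varepsilon a_i)\,\Xi_i(x,h_\theta(x)).
\end{equation}
By Lemma~\ref{lem:packets}(b), the series converges locally uniformly, almost surely. The planar field $\phi$ is obtained by substituting the random $\theta$ of Section~\ref{sec:surface} and
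\[
 a_i=a_i(\omega)=S_i\ind_{\{i\text{ is free}\}}.
\]

\begin{theorem}[Surface comparison]\label{thm:comparison}
The law of $\phi$ is invariant under $\Gamma$ and under $\phi\mapsto-\phi$. There is a coupling with $F$ in which~\eqref{eq:S1} holds with $c_0=\varepsilon\tau/16$.
\end{theorem}
\begin{proof}
Every step of the construction commutes with $\Gamma$. Negating $F'$, $(N_i)$ and $(S_i)$ preserves the joint law. It changes neither $\theta$ nor the set of free indices, so it sends $\phi$ to $-\phi$.

Apply Lemma~\ref{lem:scalar} to each pair $(W_i,\sigma_i)$. By Lemma~\ref{lem:signs}, the resulting variables $Z_i$ are independent standard Gaussians, independent of $F'$. By Lemma~\ref{lem:packets}(a), we may take $F(Lx,z)=F'(x,z)+\sum_iZ_i\Xi_i(x,z)$. Evaluating all packets at $(x,h(x))$ and using Lemmas~\ref{lem:gain} and~\ref{lem:packets}(b), we get
\[
 F(Lx,h(x))-\phi(x)
 \geq\varepsilon\sum_{i\text{ tied}}\sigma_i\Xi_i-\varepsilon^3\sum_i|\Xi_i|
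 \geq\varepsilon\tau\Bigl(\frac18-\frac1{32}-\frac1{32}\Bigr).\qedhere
\]
\end{proof}

\section{Concentration and decoupling of crossing levels}\label{sec:levels}

\subsection{Gaussian and Boolean inputs}

Let $X$ be a countable family of independent variables, each a standard Gaussian or a fair sign. A square-integrable function $u(X)$ has an orthogonal expansion in products of Hermite polynomials and signs. Write $\Pi_{\leq m}$ for the projection onto degrees at most $m$.

For a variable $v$, let $D_v$ be the partial derivative if $v$ is Gaussian, and half the difference between the values at $v=1$ and $v=-1$ if $v$ is a sign. If $u$ is homogeneous of degree $m$ in some subfamily of the variables, then $\sum_v\|D_vu\|_2^2=m\|u\|_2^2$, where the sum runs over that subfamily.

Let $X'$ be the usual copy of $X$ with coordinatewise correlation $1/2$. Then $\EE[u(X')\mid X]$ is obtained from $u$ by multiplying the part of degree $m$ by $2^{-m}$. We use hypercontractivity in the two forms
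\begin{gather}
 \|\Pi_{\leq m}u\|_2^2\leq8^m\|u\|_{9/8}^2,\label{eq:hyper-one}\\
 \PP(X\in E,\ X'\in E')\leq\bigl(\PP(X\in E)\,\PP(X\in E')\bigr)^{2/3};\label{eq:hyper-two}
\end{gather}
see~\cite[Chapters 9--11]{ODonnell}. For a purely Gaussian family $\xi$ and functions with square-integrable gradients, we also use the identity
\begin{equation}\label{eq:covariance}
 \Cov(u_1(\xi),u_2(\xi))=\int_0^1\EE\langle\nabla u_1(\xi),\nabla u_2(\xi^t)\rangle\,dt,
\end{equation}
where $\xi^t$ is a copy of $\xi$ with correlation $t$; see~\cite{Chatterjee}.

In our application, $\xi$ consists of the $N_i$ and of the coordinates of the isonormal process that defines $F'$. The full family is $X=(\xi,\omega)$. We write $\EE_\xi$ for integration over $\xi$ alone.

\subsection{Crossing levels and their derivatives}

Let $D$ be a closed axis-parallel rectangle with integer corners. Let $A$ and $A'$ be segments of $\partial D$ with integer endpoints, possibly reduced to points. The \emph{crossing level} is
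\[
 T=\sup_\gamma\min_{x\in\gamma}\phi(x),
\]
where $\gamma$ runs over paths in $D$ from $A$ to $A'$. Thus $T>\ell$ exactly when $\{\phi>\ell\}$ contains such a path.

In the proofs we use the version of $T$ defined by nearest-neighbor paths on a dyadic grid, with the minimum taken over vertices. By uniform continuity, it converges to the continuous version as the mesh tends to zero. All bounds will be uniform in the mesh.

On the grid, fix a deterministic rule which, given the values of the field, selects an optimal path and a vertex $s$ on it with $\phi(s)=T$. The same definitions apply to $\phi_{\theta,a}$. Now $T$ is a Lipschitz function of finitely many values $\phi(x)$, and always equals one of them. Two absolutely continuous functions have the same derivative almost everywhere on the set where they agree. Hence each derivative of $T$ is, almost everywhere, the derivative of $\phi(x)$ at fixed $x$, evaluated at $x=s$.

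In particular $\nabla_\xi T=e(s)$, where $e(x)=\nabla_\xi\phi(x)$. Let $e'$ be this gradient computed with any other values of $(\xi,\omega)$. Since $|\Theta'|\leq1$, Lemma~\ref{lem:packets}(b) and (c) give
\begin{equation}\label{eq:gradient}
 |\langle e(x),e'(x')\rangle|\leq Cg(|x-x'|).
\end{equation}

\begin{lemma}[Sprinkled decoupling]\label{lem:decoupling}
Let $T_1,T_2$ be crossing levels of rectangles at distance at least $R$. For $\ell\in\RR$ and $0<t\leq1$,
\[
 \PP(T_1\leq\ell,\ T_2\leq\ell)\leq\PP(T_1\leq\ell+t)\,\PP(T_2\leq\ell+t)+Ct^{-2}g(R).
\]
\end{lemma}
\begin{proof}
We may assume that $R$ is large. Take a $C^1$ function $\Psi:\RR\to[0,1]$ that equals $1$ on $(-\infty,\ell]$ and $0$ on $[\ell+t,\infty)$, with $|\Psi'|\leq2/t$. It suffices to bound the covariance of $\Psi(T_1)$ and $\Psi(T_2)$. Given $\omega$, the conditional covariance is at most $Ct^{-2}g(R)$, by~\eqref{eq:covariance} and~\eqref{eq:gradient}.

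Now change the environment at sites farther than $R/3$ from one of the rectangles. This does not change $h$ on that rectangle. It changes $a_i$ only when $j(i)$ is farther than $R/3-C$ from it. By Lemma~\ref{lem:packets}(b), the field on the rectangle changes by at most $C/R$. Thus $\EE_\xi\Psi(T_1)$ and $\EE_\xi\Psi(T_2)$ are each within $C/(Rt)$ of a $[0,1]$-valued function of the environment, and these two functions depend on disjoint sets of variables. The covariance of the two conditional means is therefore at most $C/(Rt)$. Add the two bounds.
\end{proof}

\subsection{The influence of the surface}

Fix $\eta>0$ and a nondecreasing $C^1$ function $\Psi$ that equals $0$ on $(-\infty,-2\eta]$ and $1$ on $[-\eta,\infty)$. Constants in the rest of this section may depend on $\Psi$. For a crossing level on a grid, put
\[
 u=\Psi(T),\qquad B_j=j+[-\tfrac14,\tfrac14)^2,\qquad
 E_j=\{s\in B_j,\ T>-2\eta\},\qquad\pi=\sup_{j\in J}\PP(E_j).
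\]
Moving the surface changes the field by an unbounded amount, so we do not estimate $D_vu$ directly in $L^2$. We use a smaller exponent in $\xi$ instead.

\begin{lemma}[Influences of the environment]\label{lem:influence}
With both sums over the variables $v$ of the environment,
\[
 \sum_v\EE\Bigl[\|D_vu\|_{L^{9/8}(\xi)}^2\Bigr]\leq C,\qquad
 \sum_v\|D_vu\|_{9/8}^2\leq C\pi^{1/2}.
\]
\end{lemma}
\begin{proof}
For deterministic $(\theta,a)$, define the following quantities using the field $\phi_{\theta,a}$:
\[
 \iota_j=w(s-j)\ind_{\{T>-2\eta\}}\in[0,1],\qquad p_j(\theta,a)=\EE_\xi\iota_j.
\]
Write $p_j(\omega)$ for the value at the actual $(\theta,a(\omega))$, and $q_j=\EE p_j(\omega)$. Since $w$ is summable over $J$,
\begin{equation}\label{eq:q}
 \sum_jq_j\leq C,\qquad\sup_jq_j\leq C\pi.
\end{equation}

\emph{Derivatives.}
Let $I_j$ be the set of indices attached to $j$ or to a site $k$ with $j\in P(k)$. This set has bounded size, and its sites are within a bounded distance of $j$. The variables attached to $j$ affect only $\theta_j$ and the $a_i$ with $i\in I_j$. Put
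\[
 M_j=1+\sup_{\supp\chi_j\times[-1,1]}|\partial_zF'|+\sum_i(1+|N_i|)\,w(j-j(i)).
\]
This variable depends only on $\xi$, and its moments are bounded uniformly in $j$. By~\eqref{eq:phi} and Lemma~\ref{lem:packets}(b), the derivatives of $u$ in $\theta_j$ and in $a_i$, $i\in I_j$, are bounded by $CM_j\iota_j$. H\"older's inequality gives
\begin{equation}\label{eq:holder}
 \|M_j\iota_j\|_{L^{9/8}(\xi)}\leq\|M_j\|_{18}\,\|\iota_j\|_{L^{6/5}(\xi)}\leq Cp_j(\theta,a)^{5/6}.
\end{equation}

\emph{Changing the coefficients.}
The field depends on $a$ only through the variables $W_i+\varepsilon a_i$. A bounded translate of $W$ has density at most $Ce^{C|W|}$ with respect to the law of $W$, and this has all moments. If $a$ and $a'$ agree outside $I_j$, a second use of H\"older's inequality therefore gives
\begin{equation}\label{eq:change}
 p_j(\theta,a')\leq Cp_j(\theta,a)^{9/10}.
\end{equation}

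\emph{Changing a variable.}
For almost every $t\in[-1,1]$, let $\omega^{j,t}$ be the environment in which $(y_j,G_j)$ is changed so that $\theta_j=t$. Put
\[
 \bar p_j=\frac12p_j(\omega)+\frac14\int_{-1}^1p_j(\omega^{j,t})\,dt\in[0,1].
\]
Because $\theta_j$ is uniform on the whole interval, $\EE\bar p_j=q_j$.

Let $v$ be a sign attached to $j$. Flipping it changes $(\theta,a)$ to some $(\theta',a')$. First move $a$ linearly to $a'$ at fixed $\theta$, and then move $\theta_j$ linearly to $\theta_j'$. Integrate~\eqref{eq:holder} along this path. On the first part, use~\eqref{eq:change} to compare with $p_j(\omega)$. On the second part, use it to compare with $p_j(\omega^{j,t})$. Since $\frac56\cdot\frac9{10}=\frac34$, Minkowski's and Jensen's inequalities give
\begin{equation}\label{eq:one-variable}
 \|D_vu\|_{L^{9/8}(\xi)}
 \leq Cp_j(\omega)^{3/4}+C\int_{-1}^1p_j(\omega^{j,t})^{3/4}\,dt\leq C\bar p_j^{\,3/4}.
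\end{equation}
For $v=G_j$, the same bound follows directly from~\eqref{eq:holder}.

A bounded number of variables are attached to each site. By~\eqref{eq:one-variable}, the first sum in the lemma is at most $C\sum_j\EE\bar p_j^{\,3/2}\leq C\sum_jq_j$. Since $\frac34\cdot\frac98<1$, Jensen's inequality also gives $\|D_vu\|_{9/8}\leq Cq_j^{3/4}$. The second sum is therefore at most $C\sum_jq_j^{3/2}$. Both claims now follow from~\eqref{eq:q}.
\end{proof}

\subsection{A sharp threshold in the absence of percolation}

We shall argue by contradiction from the hypothesis
\begin{equation}\tag{NP}\label{eq:NP}
 \text{almost surely, }\{\phi\geq-4\eta\}\text{ has no unbounded component.}
\end{equation}
Let $\pi_*(R)$ be the supremum, over unit squares, of the probability that a path in $\{\phi\geq-4\eta\}$ starts in the square and travels a distance at least $R$. If such paths exist for every $R$, then by compactness this closed set has an unbounded component. By periodicity, \eqref{eq:NP} therefore implies $\pi_*(R)\to0$.

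\begin{theorem}[Sharp threshold]\label{thm:sharp}
Assume~\eqref{eq:NP}. As $R\to\infty$,
\[
 \PP(T\leq-2\eta)\,\PP(T\geq-\eta)\longrightarrow0,
\]
uniformly over all crossing levels for which $A$ and $A'$ are at distance at least $R$.
\end{theorem}
\begin{proof}
The product is at most $\Var\Psi(T)$. Work first on a grid. Write $u=\sum_{k,l}u_{k,l}$, where $u_{k,l}$ has degree $k$ in $\xi$ and degree $l$ in $\omega$. Fix integers $k_0,l_0,r\geq1$. We bound four parts of the variance.

\emph{High degree in $\xi$.}
By~\eqref{eq:gradient},
\[
 \sum_{k>k_0,\ l\geq0}\|u_{k,l}\|_2^2\leq\frac{\EE\|\nabla_\xi u\|^2}{k_0}\leq\frac C{k_0}.
\]

\emph{Low degree in $\xi$ and high degree in $\omega$.}
For an environment variable $v$, the operator $D_v$ commutes with the projection $\Pi^\xi_{\leq k_0}$ onto degrees at most $k_0$ in $\xi$. Apply~\eqref{eq:hyper-one} in $\xi$ alone, at fixed $\omega$. By Lemma~\ref{lem:influence},
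\[
 \sum_{k\leq k_0,\ l>l_0}\|u_{k,l}\|_2^2
 \leq\frac1{l_0}\sum_v\|\Pi^\xi_{\leq k_0}D_vu\|_2^2\leq\frac{C8^{k_0}}{l_0}.
\]

\emph{Degree zero in $\xi$ and low degree in $\omega$.}
Apply~\eqref{eq:hyper-one} in all the variables. By Lemma~\ref{lem:influence},
\[
 \sum_{1\leq l\leq l_0}\|u_{0,l}\|_2^2\leq\sum_v\|\Pi_{\leq l_0}D_vu\|_2^2\leq C8^{l_0}\pi^{1/2}.
\]

\emph{The remaining low degrees.}
We have
\[
 \sum_{k,l}k\,2^{1-k-l}\|u_{k,l}\|_2^2=\EE\langle\nabla_\xi u(X),\nabla_\xi u(X')\rangle
 \leq C\sum_{j,j'}g(|j-j'|)\,\PP(X\in E_j,\ X'\in E_{j'}),
\]
by~\eqref{eq:gradient} and because $\Psi'(T)$ vanishes unless $T>-2\eta$. The events $E_j$ are disjoint, so the pairs with $|j-j'|>r$ contribute at most $Cg(r)$. By~\eqref{eq:hyper-two}, the other pairs contribute at most
\[
 Cr^2\sum_j\PP(E_j)^{4/3}\leq Cr^2\pi^{1/3}.
\]
Thus the terms with $1\leq k\leq k_0$ and $l\leq l_0$ have total weight at most $C2^{k_0+l_0}(g(r)+r^2\pi^{1/3})$.

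Together, these bounds give
\begin{equation}\label{eq:variance}
 \Var u\leq\frac C{k_0}+\frac{C8^{k_0}}{l_0}+C8^{k_0+l_0}\bigl(g(r)+r^2\pi^{1/3}\bigr).
\end{equation}
On $E_j$, a grid path from $A$ to $A'$ passes through $B_j$, and $\phi>-2\eta$ at all its vertices. One of its endpoints is at distance at least $R/2$ from $s$. With probability tending to one as the mesh tends to zero, $\phi$ oscillates by less than $\eta$ on every grid edge in $D$. Hence $\limsup\pi\leq\pi_*(R/2)$ in this limit.

Consequently~\eqref{eq:variance} holds for the continuous crossing level, with $\pi_*(R/2)$ in place of $\pi$. Let $R$, $r$, $l_0$ and $k_0$ tend to infinity, in this order.
\end{proof}

\section{Percolation of the symmetric planar field}\label{sec:planar}

A rectangle is \emph{crossed at level $\ell$} if $\{\phi>\ell\}$ contains a path in the rectangle joining its two short sides. For a square we specify the direction. All translations below are by integer vectors.

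\subsection{From squares to long rectangles}

The next proof is the argument of Tassion~\cite{Tassion}, with Theorem~\ref{thm:sharp} and a union bound in place of positive association.

\begin{lemma}[Long crossings along a sequence of scales]\label{lem:rsw}
Assume~\eqref{eq:NP}. There is a sequence of integers $R\to\infty$ along which the probability that $[0,3R]\times[0,R]$ is crossed at level $-2\eta$ tends to one.
\end{lemma}
\begin{proof}
In this proof $m$ runs over powers of two, and $Q_m=[-m,m]^2$. The open sets $\{\phi>-\eta\}$ and $\{\phi<\eta\}$ cover $Q_m$. By planar duality, either the first contains a left--right crossing or the second contains a top--bottom crossing. The two events have the same probability by Theorem~\ref{thm:comparison}, so each has probability at least $1/2$.

For an interval $\Delta$, let $T_m(\Delta)$ be the crossing level in $Q_m$ from the left side to $\{m\}\times\Delta$. By reflection, $\PP(T_m([0,m])>-\eta)\geq1/4$. Let $\alpha_m$ be the largest integer $\alpha\in[0,m]$ such that
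\[
 \PP\bigl(T_m([\alpha,m])>-\eta\bigr)\geq\tfrac18.
\]
If $\alpha_m<m$, maximality gives
\begin{equation}\label{eq:alpha}
 \PP\bigl(T_m([0,\alpha_m+1])>-\eta\bigr)\geq\tfrac18.
\end{equation}
If $\alpha_m=0$, this implies $\pi_*(2m)\geq1/8$. Thus $\alpha_m\geq1$ for all large $m$.

By Theorem~\ref{thm:sharp}, each of these crossings occurs at level $-2\eta$ with probability tending to one. So do the square crossings, and the images of all these events under $\Gamma$. We use only a bounded number of them at a time.

Combine the four reflections of the crossing to $\{m\}\times[\alpha_m,m]$ with a top--bottom crossing of $Q_m$. With probability tending to one, this gives a path-connected set $\mathcal X_m\subset Q_m\cap\{\phi>-2\eta\}$ that meets all four segments
\[
 \{\pm m\}\times[\alpha_m,m],\qquad\{\pm m\}\times[-m,-\alpha_m].
\]

\emph{Case 1: $\alpha_m\geq\gamma m$ along a subsequence, for some $\gamma>0$.}
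Consider such sets in the squares $Q_m+(0,k\alpha_m)$, $0\leq k\leq\lceil8/\gamma\rceil$. Two disjoint connected sets, each joining the two sides of the strip $[-m,m]\times\RR$, must lie one above the other. This is impossible for two consecutive sets. Indeed, on the left side of the strip, the set with index $k$ has points at heights at most $(k-1)\alpha_m$ and at least $(k+1)\alpha_m$. The next set has points at heights at most $k\alpha_m$ and at least $(k+2)\alpha_m$. The union of all the sets is therefore connected, and it crosses $[-m,m]\times[0,6m]$. Rotate and take $R=2m$.

\emph{Case 2: $\alpha_m/m\to0$.}
Since $\alpha_m\geq1$ eventually, the ratio $\alpha_m/m$ cannot be eventually nondecreasing. Hence $\alpha_{2m}+1\leq2\alpha_m$ for infinitely many $m$. For such $m$, consider the square
\[
 [-3m,m]\times[-\alpha_m-2m,-\alpha_m+2m].
\]
It is a translate of $Q_{2m}$ and contains $Q_m$. By~\eqref{eq:alpha} at scale $2m$, with probability tending to one it contains a path at level $-2\eta$ from its left side to $\{m\}\times[-\alpha_m,\alpha_m]$.

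This path meets $\mathcal X_m$, because $\mathcal X_m$ joins two points of the right side lying on either side of that segment. The same holds for the mirror image of the event in the vertical axis. The two paths and $\mathcal X_m$ together cross a $6m\times4m$ rectangle. Four translates of this crossing, with successive shifts $2m$, are joined by top--bottom crossings of the three squares in which consecutive rectangles overlap. This crosses a $12m\times4m$ rectangle. Take $R=4m$.
\end{proof}

\subsection{Renormalization}

\begin{theorem}[Percolation at every negative level]\label{thm:planar}
For every $\eta>0$, the set $\{\phi\geq-4\eta\}$ has an unbounded component with positive probability.
\end{theorem}
\begin{proof}
Suppose that~\eqref{eq:NP} holds. Take a large $R_0$ from Lemma~\ref{lem:rsw}, and put
\[
 R_k=5^kR_0,\qquad t_k=(\log R_k)^{-5/4},\qquad\ell_0=-2\eta,\qquad\ell_{k+1}=\ell_k-t_k.
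\]
For large $R_0$ we have $\sum_kt_k\leq\eta$, so $\ell_k\geq-3\eta$ for all $k$. Let $f_k$ be the probability that $[0,3R_k]\times[0,R_k]$ is not crossed at level $\ell_k$.

A $15R_k\times R_k$ rectangle is crossed if seven overlapping $3R_k\times R_k$ rectangles are crossed and their six overlaps have top--bottom crossings. It therefore fails to be crossed at level $\ell_k$ with probability at most $13f_k$.

The rectangle defining $f_{k+1}$ contains two such long rectangles at distance $3R_k$. If it is not crossed, neither of them is. Lemma~\ref{lem:decoupling} gives
\[
 f_{k+1}\leq169f_k^2+C(\log R_k)^{-3/2}.
\]
Choose $R_0$ so that $f_0\leq1/400$ and the last term is at most $1/800$. By induction, $f_k\leq1/400$ and
\[
 f_{k+1}\leq\tfrac12f_k+C(\log R_k)^{-3/2}.
\]
Hence $\sum_kf_k<\infty$.

Consider $[0,15R_k]\times[0,R_k]$ for even $k$ and $[0,R_k]\times[0,15R_k]$ for odd $k$. By the Borel--Cantelli lemma, almost surely all but finitely many of these rectangles are crossed at level $-3\eta$. Crossings of consecutive rectangles intersect. Their union is an unbounded connected subset of $\{\phi>-3\eta\}$, contrary to~\eqref{eq:NP}.
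\end{proof}

\section{Unbounded nodal components}\label{sec:completion}

The last step is deterministic. We use two facts from point-set topology~\cite{Kuratowski}. First, if $A$ is a connected subset of a connected space $M$ and $O$ is a component of $M\setminus A$, then $M\setminus O$ is connected. Second, a closed convex subset of Euclidean space is unicoherent: whenever it is the union of two closed connected sets, their intersection is connected.

\begin{lemma}[Two unbounded phases have an unbounded interface]\label{lem:interface}
Let $f:\mathbb S_b\to\RR$ be continuous. If $\{f>\ell\}$ and $\{f<\ell\}$ both have unbounded components, then so does $\{f=\ell\}$.
\end{lemma}
\begin{proof}
All topological notions are relative to $\mathbb S_b$. Let $O_+$ and $O_-$ be the two unbounded components. The set $O_-$ is disjoint from $\overline{O_+}$. Let $O$ be the component of $\mathbb S_b\setminus\overline{O_+}$ that contains it. The closed sets $\overline O$ and $\mathbb S_b\setminus O$ are connected and cover $\mathbb S_b$, so their intersection $\partial O$ is connected. Also,
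\[
 \partial O\subset\partial O_+\subset\{f=\ell\}.
\]
If $\partial O$ were bounded, it would miss the connected set $\{(x,z)\in\mathbb S_b:|x|>R\}$ for large $R$. That set would then lie entirely inside $O$ or entirely outside $O$. This is impossible, because it meets both $O_-$ and $O_+$.
\end{proof}

\begin{proof}[Completion of the main theorem]
By Theorem~\ref{thm:planar} with $\eta=c_0/8$, with positive probability $\{\phi\geq-c_0/2\}$ has an unbounded component. By Theorem~\ref{thm:comparison}, its image under the continuous map $x\mapsto(Lx,h(x))$ is an unbounded connected subset of $\{F\geq c_0/2\}\cap\mathbb S_b$.

Put $c=c_0/4$. The event that $\{F>c\}\cap\mathbb S_b$ has an unbounded component has positive probability and is invariant under horizontal translations. Since $K$ tends to zero, $F$ is mixing under these translations. The event therefore has probability one. By symmetry, the same is true for $\{F<-c\}\cap\mathbb S_b$.

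On the intersection of these two events, both $\{F>\ell\}\cap\mathbb S_b$ and $\{F<\ell\}\cap\mathbb S_b$ have unbounded components for every $\ell\in[-c,c]$. Lemma~\ref{lem:interface} gives the unbounded component of $\{F=\ell\}\cap\mathbb S_b$.
\end{proof}

\end{document}
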